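\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amsfonts,amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\Try}{\textsc{Try}}

\title{Edit Distance in Polylogarithmic Depth and Near-Optimal Work}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic parallel algorithms for the edit distance of similar strings. If two strings of length at most $n$ are at distance $k$, the distance can be found sequentially in $O(n+k^2)$ time. The known parallel algorithms either take about $k$ rounds or perform about $nk$ work. We show that $\Ot(n+k^2)$ work and polylogarithmic depth can be achieved together, even when an optimal sequence of edits is required. For the $k$-difference pattern matching problem we give a polylogarithmic depth solution with $\Ot(nk)$ work. It follows that bounded edit distance has Boolean circuits of size $\Ot(n+k^2)$ and polylogarithmic depth. Under the Strong Exponential Time Hypothesis the exponent of $k$ in our work bound for edit distance is optimal. We close with some questions that remain open.
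\end{abstract}

\section{Introduction}

We ask how quickly two similar strings can be compared in parallel without wasting work. The \emph{edit distance} of two strings is the least number of insertions, deletions and substitutions that turns one into the other. We write $n$ for the input length and $k$ for the distance. The \emph{work} of a parallel algorithm is its total number of operations and its \emph{depth} is its number of parallel steps. The aim is polylogarithmic depth with work close to the best sequential running time. Throughout, $\Ot$ hides factors polylogarithmic in~$n$.

The sequential bound of $O(n+k^2)$ goes back to Myers~\cite{Myers} and to Landau and Vishkin~\cite{LV88}. Their method finds the furthest points reachable with $e$ edits from the furthest points reachable with $e-1$ edits. Each round is easy to parallelise, as was shown in the 1980s~\cite{LV89}, but the $k$ rounds must follow one another. Polylogarithmic depth can be had by divide and conquer on the dynamic programming table~\cite{AALM}, at the price of examining a whole band of that table. The best bounds we are aware of still reflect this choice. Ding, Dong, Gu, Liu and Sun~\cite{DDGLS} obtain either $O(n+k^2)$ work with $\Ot(k)$ depth, or $\Ot(nk)$ work with polylogarithmic depth. For $k=\sqrt n$, one of the two measures is a factor of about $\sqrt n$ too large.

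We show that no such choice is needed. Our starting point is the way Clifford, Jalsenius, Porat and Sach~\cite{CJPS} match one pattern against many streams. A string within $k$ edits of a reference string consists of $O(k)$ substrings of the reference and single symbols. Queries that compare it with the reference therefore reduce to queries that compare the reference with itself, and one read-only structure for the latter serves every stream. They use this to save space, with longest common extension queries. We use it to save work. Bands of the dynamic programming table take the place of streams, and a query returns the entire effect of a substring on a band. These effects can be multiplied in a balanced tree, which removes the $k$ rounds.

In Section~\ref{sec:networks} we review how a part of the table is represented by a comparator network. Section~\ref{sec:band} gives the reduction to self-comparisons. In Section~\ref{sec:kdiff} we apply it to $k$-difference matching, obtaining $\Ot(nk)$ work and polylogarithmic depth. For edit distance the full self-comparison structure is too expensive. We show in Section~\ref{sec:oracle} that it can be built cheaply wherever two low-cost alignments avoid each other, and in Section~\ref{sec:edit} that it is needed nowhere else. This gives our main result, $\Ot(n+k^2)$ work and polylogarithmic depth. Section~\ref{sec:circuits} treats circuits and optimality, and Section~\ref{sec:open} lists open problems.

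\section{Related work}

Apostolico, Atallah, Larmore and McFaddin~\cite{AALM} compute all boundary distances of an $m\times n$ table with $\Ot(nm)$ work and polylogarithmic depth. This also solves the $k$-difference problem for a pattern of length $m$ and a text of length $n$. Landau and Vishkin~\cite{LV89} solve that problem with $\Ot(nk)$ work and $\Ot(k)$ depth. Sequentially, their $O(nk)$ bound has been improved for small $k$, most recently to $\Ot(n+k^3n/m)$ by Kociumaka~\cite{Koc26}.

The description of a text by substrings of a pattern, called a p-representation in~\cite{CJPS}, has its origins in~\cite{ALLS,CS10}. The algebra we use is Tiskin's seaweed monoid~\cite{Tiskin,Tiskin15}, in the comparator form of Krusche and Tiskin~\cite{KT}. Its parallel multiplication algorithm is due to Cao, Huang and Su~\cite{CHS}. Charalampopoulos, Kociumaka and Wellnitz applied seaweeds in a band to sequential pattern matching~\cite{CKW22}. They also reused a comparison of the pattern with itself for weighted matching~\cite{CKW25}.

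Sections~\ref{sec:oracle} and~\ref{sec:edit} owe much to sequential work on weighted edit distance. Cassis, Kociumaka and Wellnitz~\cite{CKW23} exploit the fact that two disjoint cheap alignments force a string to be repetitive. Gorbachev and Kociumaka~\cite{GK} join optimal alignments of two halves by recomputing a repetitive part around the cut, and share distance matrices between pairs of grammar symbols. These recursions need a bound on the cost of each subproblem. It comes from guessing and verifying recursively, or from an approximate alignment computed beforehand, and neither is evidently available in polylogarithmic depth. We instead leave the endpoints of subproblems free. A subproblem of cost $c$ must then be examined in about $k/c$ different bands, and the sharing idea of~\cite{CJPS} makes this affordable.

\subsection{Preliminaries and the alignment grid}

We use a deterministic CREW PRAM with words of $O(\log n)$ bits, where a symbol fits in a word. A procedure is \emph{fast} if its depth is $\log^{O(1)}n$. Sorting and prefix sums, which also handle processor allocation, are fast with near-linear work. Strings are indexed from $0$, and $X[i\dd i')$ denotes $X[i]\cdots X[i'-1]$. By naming all substrings whose length is a power of two~\cite{KMR}, which takes $O(\log n)$ rounds of sorting, we can test any two substrings of the input for equality in constant time.

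Write $\ed$ for edit distance and $\id$ for the distance in which only insertions and deletions are allowed. Thus $\id(X,Y)=|X|+|Y|-2\ell$, where $\ell$ is the length of a longest common subsequence. Let $X^{\$}$ be $X$ with a new symbol $\$$ inserted after every symbol. The next lemma is known~\cite{Tiskin}. We give the proof since it also shows how to recover the edits.

\begin{lemma}\label{lem:dollar}
We have $\id(X^{\$},Y^{\$})=2\ed(X,Y)$. A longest common subsequence of $X^{\$}$ and $Y^{\$}$, given by its matched positions, can be turned fast into an optimal edit sequence with $\Ot(n)$ work.
\end{lemma}
\begin{proof}
An alignment of $X$ and $Y$ with $\mu$ equal pairs and $\sigma$ substituted pairs costs $|X|+|Y|-(2\mu+\sigma)$. It gives a common subsequence of $X^{\$}$ and $Y^{\$}$ of length $2\mu+\sigma$. Conversely, take a common subsequence, and call an original symbol together with the following $\$$ a unit. A match of original symbols shares a unit with at most one match of $\$$ symbols, since two such matches would cross. Discard those $\$$ matches. The remaining matches pair up units in order, and $2\mu+\sigma$ for this alignment is at least the length of the subsequence.
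\qed
\end{proof}

We therefore work with $\id$. The \emph{grid} of $X$ and $Y$ has a vertex $(i,j)$ for each \emph{row} $0\leq i\leq|X|$ and each \emph{column} $j\in\mathbb Z$. The \emph{diagonal} of $(i,j)$ is $j-i$. Edges of cost $1$ lead from $(i,j)$ to $(i+1,j)$, $(i,j+1)$ and $(i,j-1)$. A \emph{free} edge of cost $0$ leads to $(i+1,j+1)$ unless the \emph{cell} $(i,j)$ is \emph{blocked}. The cell is unblocked exactly when $X[i]$ and $Y[j]$ exist and are equal.

An edge changes the diagonal by exactly its cost, in absolute value. We store a path as its endpoints and the list of its edges of cost $1$. We also pad $Y$ on both sides with $O(n)$ copies of a new symbol, enough for every position of $Y$ used below to exist. The padding does not alter the grid, the indexing of $Y$ or the meaning of $|Y|$. The leftward edges are only a convenience, as the next lemma shows.

\begin{lemma}\label{lem:grid}
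For $j\leq j'$, the distance from $(0,j)$ to $(|X|,j')$ is $\id(X,Y[j\dd j'))$. A cheapest path can be turned fast into a longest common subsequence with $\Ot(n)$ work.
\end{lemma}
\begin{proof}
A common subsequence of length $\ell$ gives a path of cost $|X|+(j'-j)-2\ell$. Conversely, take a path with $M$ free edges and $L$ leftward edges. Exactly $j'-j+L$ of its edges increase the column, so its cost is $|X|+(j'-j)-2(M-L)$. For each $y\in[j,j')$ select the first edge from column $y$ to column $y+1$. The selected edges occur in order of $y$ and include all but $L$ of the edges that increase the column. Hence at least $M-L$ of them are free, and these form a common subsequence.
\qed
\end{proof}

\section{Comparator networks in the grid}\label{sec:networks}

A \emph{profile} is a function $v:\mathbb Z\to\mathbb Z$ all of whose \emph{steps} $v(d)-v(d-1)$ are $\pm1$. The operation $e_d$ replaces $v(d)$ by $\min(v(d-1),v(d+1))+1$. It compares steps $d$ and $d+1$ and puts the larger first, so it is a comparator on two adjacent wires and maps profiles to profiles. A \emph{network} is a sequence of such comparators. It has \emph{width} at most $L$ if their indices lie in an interval of length $L$.

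For a network $U$ on $L$ wires, let $\pi_U$ be its output on the input $(1,\dots,L)$. We rely on the following result. The product in it is known as the seaweed, sticky or implicit unit-Monge product.

\begin{lemma}[Tiskin~\cite{Tiskin15}; Cao, Huang and Su~\cite{CHS}]\label{lem:product}
The permutation $\pi_{UV}$ of a concatenation is determined by $\pi_U$ and $\pi_V$. It can be computed from them deterministically with $L\log^{O(1)}L$ work and $O(\log^3L)$ depth.
\end{lemma}

We store a network as an interval of wires and two permutations, one for the network and one for its reversal. Adding a constant to all indices only moves the interval. To concatenate two networks, we extend their permutations by fixed points to a common interval and use Lemma~\ref{lem:product}.

One product also suffices to apply a stored network $U$ to a profile. Choose a permutation $\sigma$ that has its largest values where the steps are $+1$. Some network $V$ has $\pi_V=\sigma$, since $\sigma$ is reached from the identity by adjacent swaps that each create an inversion. Then $\pi_{VU}$ is the output of $U$ on $\sigma$, and Lemma~\ref{lem:product} computes it from $\sigma$ and $\pi_U$. Comparators commute with thresholding, so this gives the new steps. Prefix sums give the new values.

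For a finite set $S$ of cells, let $N(S)$ have one comparator $e_{j-i}$ for each $(i,j)\in S$, taken row by row and from left to right within a row.

\begin{lemma}\label{lem:network}
Let $S$ be a finite set of cells in rows $a,\dots,b-1$.
\begin{enumerate}
\item If $S$ is cut into an upper part $S_1$ and a lower part $S_2$, or into a left part $S_1$ and a right part $S_2$, then $N(S)$ equals $N(S_1)N(S_2)$ up to exchanges of commuting comparators.
\item Let $D$ be a nonempty finite set of diagonals of one parity, and let $v(d)=\min_{d'\in D}|d-d'|$. Consider the grid in which exactly $S$ is blocked. Applying $N(S)$ to $v$ gives, for each $d$, the distance from the diagonals $D$ in row $a$ to diagonal $d$ in row $b$. Applying the reversal gives the distance from diagonal $d$ in row $a$ to the diagonals $D$ in row $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
In part 1 only the second kind of cut changes the order. If $(i,j)$ and $(i',j')$ change places, then $i<i'$ and $j>j'$, say. Their diagonals differ by at least two, so their comparators use disjoint wires.

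For part 2, $v$ gives the distances in row $a$ and is a profile. Suppose that a profile $v$ gives the distances in some row, and let $u$ be the result of that row's comparators. Then $u(d)=v(d)$ if the cell on diagonal $d$ is unblocked, and otherwise $u(d)=\min(u(d-1),v(d+1))+1$. Hence every $u(d)$ is the cost of a path to the next row. Moreover $u$ is a profile, $u(d)\leq v(d+1)+1$ for all $d$, and $u(d)\leq v(d)$ at unblocked cells. No edge into or within the next row can therefore improve $u$, and $u$ gives the distances there. The claim about the reversal follows by turning the grid through half a revolution and reversing its edges.
\qed
\end{proof}

The network of a set of cells within $L$ consecutive columns of one row can be built fast with $\Ot(L)$ work, by halving the columns recursively and using part~1.

\section{Distance queries in a band}\label{sec:band}

We now reduce the comparison of $X$ with $Y$ to comparisons of $Y$ with itself. The shared read-only structure is the following.

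\begin{definition}
A \emph{$w$-oracle} for an interval $J$ of positions of $Y$ takes an interval $[y,y')\subseteq J$ and returns $N(S)$, fast and with $\Ot(w)$ work. Here $S$ may be any set of cells $(i,j)$ with $y\leq i<y'$ and $Y[i]\neq Y[j]$ that contains all such cells with $|j-i|\leq w$ and none with $|j-i|>3w$.
\end{definition}

Oracles for two overlapping intervals give an oracle for their union, by splitting the query. For the rest of this section fix rows $a<b$, a diagonal $g$ and an integer $c\geq1$. Put $\Delta=[g-2c,g+2c]$, and assume that we have a $4c$-oracle for $[a+g-2c,\,b+g+2c)$.

Call an interval $[x,x')\subseteq[a,b)$ a \emph{region} if $X[x\dd x')=Y[x+\delta\dd x'+\delta)$ for some $\delta\in\Delta$. This can be tested with $O(c)$ work. Regions correspond to the p-regions of~\cite{CJPS}. We find them by halving, since a greedy scan would be sequential.

\begin{lemma}\label{lem:regions}
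Given $[x,x')\subseteq[a,b)$ and $c'\leq c$, a fast procedure with $\Ot(c(c'+1))$ work does one of the following. Either it correctly reports that no path of cost at most $c'$ leads from row $x$ to row $x'$ within the diagonals $\Delta$, or it returns a network $N(S)$ of width $O(c)$. In the second case $S$ consists of blocked cells in the rows $[x,x')$ and includes all those whose diagonal is in $\Delta$.
\end{lemma}
\begin{proof}
Starting with $[x,x')$, we halve, level by level, each interval that is neither a region nor a single row. Suppose that a path as in the statement exists, and cut it at its first vertex in each row. Its part over an interval that is not a region has positive cost. So if more than $c'$ intervals on one level are not regions, we stop and report that there is no path. Otherwise we end with $O((c'+1)\log n)$ regions and single rows.

For a single row we build the network of its blocked cells in $\Delta$ directly. For a region with shift $\delta$ we query the oracle on the matching substring of $Y$, and read each returned cell $(i+\delta,j)$ as $(i,j)$. This adds $\delta$ to all indices of the network. As $X[i]=Y[i+\delta]$, all cells obtained are blocked. All blocked cells of the region with $j-i\in\Delta$ are obtained, because then $|j-i-\delta|\leq4c$. We concatenate the networks in a balanced tree. All their indices are within $O(c)$ of $g$, so each product takes $\Ot(c)$ work.
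\qed
\end{proof}

\begin{lemma}\label{lem:band}
Let $D\subseteq[g-c,g+c]$. A fast procedure with $\Ot(c^2)$ work finds all vertices of row $b$ at distance at most $c$ from the diagonals $D$ in row $a$, together with their distances. A cheapest path to any one of them can be found within the same bounds.
\end{lemma}
\begin{proof}
We treat the two parities in $D$ separately. In any grid, a path of cost at most $c$ from $D$ stays within $\Delta$. Apply Lemma~\ref{lem:regions} to $[a,b)$ with $c'=c$. If it reports that there is no path, we are done. Otherwise the true grid and the grid in which only $S$ is blocked have the same paths of cost at most $c$ from $D$ to row $b$. Lemma~\ref{lem:network} then gives the distances.

To find a path we follow Hirschberg~\cite{Hirschberg}. The reversed network gives a best starting vertex. We maintain a sequence of vertices, from this one to the target, whose consecutive distances are known and add up to the optimum. Consider consecutive vertices $u,u'$ at distance $c'$. Any path of cost at most $c'$ from $u$ extends to one of cost at most $c$ from $D$, so it stays within $\Delta$.

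If $c'=0$, we join $u$ to $u'$ by free edges. If they are in adjacent rows, we try the $O(c)$ possible edges between these rows. Otherwise we apply Lemma~\ref{lem:regions} with bound $c'$ to both halves of the rows between them. We run the first network from $u$ and the reversal of the second from $u'$, and insert a vertex of the middle row that minimises the sum. By the previous paragraph this sum is $c'$ and both terms are true distances. There are $O(\log n)$ rounds of such refinements. In each, the positive values $c'$ add up to at most $c$, so the work is $\Ot(c^2)$.
\qed
\end{proof}

\section{$k$-difference in parallel}\label{sec:kdiff}

Let $P$ be a pattern of length $m$ and $T$ a text of length $n$, with $1\leq k\leq m\leq n$. For each $j'$, the $k$-difference problem asks for $\min_{j\leq j'}\ed(P,T[j\dd j'))$ if this is at most $k$. Here we can afford an oracle for the whole text, which all bands then share.

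\begin{lemma}\label{lem:plain}
A $w$-oracle for $J$ can be built fast with $\Ot(|J|w)$ work.
\end{lemma}
\begin{proof}
For each $i\in J$ build the network of the cells $(i,j)$ with $Y[i]\neq Y[j]$ and $|j-i|\leq w$. Place these at the leaves of a balanced tree and store the concatenation at each node. A query concatenates $O(\log n)$ stored networks.
\qed
\end{proof}

\begin{theorem}\label{thm:kdiff}
The $k$-difference problem can be solved deterministically with $\Ot(nk)$ work and polylogarithmic depth.
\end{theorem}
\begin{proof}
Put $X=P^{\$}$, $Y=T^{\$}$ and $c=2k$, and build one $4c$-oracle for all $O(n)$ positions needed. Divide the even diagonals in $[0,2n]$ into $O(n/k)$ groups, each within an interval of length $2c$. Apply Lemma~\ref{lem:band} to all groups in parallel, with $a=0$ and $b=2m$. This takes $\Ot(nk)$ work in total.

For each column $2j'$ take the least distance reported and halve it. By Lemmas~\ref{lem:dollar} and~\ref{lem:grid}, the distance from a start in column $2j\leq2j'$ is $2\ed(P,T[j\dd j'))$. A start with $j>j'$ costs more than $2m\geq c$, by the difference of the diagonals, and is never reported.
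\qed
\end{proof}

\section{Oracles for repetitive strips}\label{sec:oracle}

For edit distance, Lemma~\ref{lem:plain} would cost $\Ot(nk)$. In this section we give a construction that is allowed to fail, but is cheap and succeeds whenever two low-cost paths avoid each other. It cuts the comparison of $Y$ with itself into rectangles and computes equal rectangles only once.

\subsection{A consistent tree}

We first parse the padded string $Y$ by a standard form of locally consistent parsing~\cite{CV,MSU,SV}. Each level partitions the positions into labelled intervals called \emph{blocks}. Level $0$ consists of single positions, labelled by their symbols. We then alternate two steps until one block remains.

\begin{enumerate}
\item Merge each maximal run of equally labelled blocks.
\item Let the labels be $u_1,\dots,u_q$, where neighbours now differ. For $i\geq2$ let $t$ be the lowest bit in which $u_i$ and $u_{i-1}$ differ, and let $\chi_i$ be $2t$ plus that bit of $u_i$. Keep the boundary before $u_i$ exactly when $3\leq i\leq q-1$ and $\chi_i<\min(\chi_{i-1},\chi_{i+1})$, and remove all other internal boundaries.
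\end{enumerate}

After each step we give the new blocks $O(\log n)$-bit labels by sorting. Two of them get the same label exactly when their children have the same sequence of labels. Neighbouring values $\chi_i$ differ and there are $O(\log n)$ possible values. So step 2 forms blocks with at least two and at most $O(\log n)$ children, and there are $O(\log n)$ levels. In both steps, whether a boundary is kept depends only on the two labels on each side of it.

\begin{lemma}\label{lem:consistent}
Suppose that $Y[y\dd y')=Y[y-p\dd y'-p)$. Call a block $Z$ \emph{good} if $Z\subseteq[y,y')$ and $Z-p$ is a block of the same level and label. All but $O(\log^2n)$ of the blocks that meet $[y,y')$ are good.
\end{lemma}
\begin{proof}
We show that the level-$\ell$ blocks meeting $[y,y')$ include a sequence of consecutive good blocks that omits at most $4\ell$ of them. This is clear for $\ell=0$. Given the sequence on level $\ell$, each boundary with two of its members on either side is treated alike in both copies. The new blocks between the first and the last such boundary that is kept are consecutive and good. Every other new block meeting $[y,y')$ contains an omitted block, or one of the first two or last two members of the sequence. Summing over the levels gives the bound.
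\qed
\end{proof}

We turn the parse into a binary tree. A block with one child is identified with that child. For a block $Z$ with $t\geq2$ children, we split the children recursively into the first $\lfloor t/2\rfloor$ and the last $\lceil t/2\rceil$. We say that $Z$ \emph{owns} the groups that arise, including the single children but not $Z$ itself. The tree has height at most $h$, where $h=\Theta(\log^2n)$.

Two nodes have the same \emph{type} if their subtrees are identical, including the symbols at the leaves. Blocks of the same level and label have the same type. A block formed in step 2 owns $O(\log n)$ nodes. A block formed in step 1 owns nodes of $O(\log n)$ types, since halving produces at most two group sizes at each depth.

For a power of two $s$ smaller than the padded length of $Y$, let $F_s$ be the set of maximal nodes of length at most $s$. It partitions the positions, and $F_{s/2}$ refines $F_s$. The parent of a node in $F_s$ is longer than $s$, and at each depth at most $L/s+2$ such parents meet a given interval of length $L$. Hence
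\begin{equation}\label{eq:density}
\text{an interval of length $L$ meets $O(h(L/s+1))$ nodes of $F_s$.}
\end{equation}
The tree, names for the types and all sets $F_s$ as sorted arrays are computed once, fast and with $\Ot(n)$ work. Naming the types takes $h$ rounds of sorting.

\subsection{Counting rectangles}

Let $c\leq K=O(n)$ be powers of two and let $x\leq x'$ be rows. Put $w=4c$ and $J=[x-5K,x'+5K)$. For each $A\in F_w$ that meets $J$, let $C(A)$ be the union of the nodes of $F_w$ that contain a position within $w$ of a position of $A$. The rectangle $A\times C(A)$ contains all cells $(i,j)$ with $i\in A$ and $|j-i|\leq w$, and none with $|j-i|>3w$. For a power of two $s\leq w$, let $Q_s$ be the set of pairs of types of nodes $A',B'\in F_s$ with $A'\subseteq A$ and $B'\subseteq C(A)$ for some such $A$.

We call the strip from row $x$ to row $x'$ \emph{repetitive} if $x'-x\leq4K$, or if two vertex-disjoint paths lead from row $x$ to row $x'$, each of cost at most $c$ and within the diagonals $[-2K,2K]$.

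\begin{lemma}\label{lem:count}
There is a fixed $\lambda=O(\log^5n)$ such that, if the strip is repetitive, $|Q_s|\leq\lambda Kc/s$ for every $s$.
\end{lemma}
\begin{proof}
We will move each pair of nodes to the left, keeping its types, until one of its members is of a rare kind.

\emph{Shifts.} Let the \emph{core} be $[x+2K,x'-2K)$. If it is nonempty, the two paths exist. In each row they visit disjoint intervals of columns. Their order cannot change between rows, as an edge to the next row raises the column by $0$ or $1$. We may thus speak of the left and the right path.

For each $y$ in the core, the right path has a first edge from column $y$ to column $y+1$, and these edges occur in order of $y$. Call $y$ \emph{copied} if this edge is free and the left path also leaves the same row by a free edge. In that case let $p(y)\in[1,4K]$ be the difference between the diagonals of the two edges. Both edges match the same symbol of $X$, so $Y[y]=Y[y-p(y)]$.

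Each uncopied position can be charged to a different edge of cost $1$, so there are at most $2c$ of them. The total variation of $p$ over the copied positions, in increasing order, is also at most $2c$. Hence the copied positions form at most $4c+1$ intervals with constant $p$, which we call \emph{segments}.

Call a node of $F_s$ \emph{movable} if its owner is good, in the sense of Lemma~\ref{lem:consistent}, for some segment and its shift $p$. The owner's whole subtree then reappears $p$ positions earlier. Moving the node left by $p$ therefore gives a node of $F_s$ of the same type.

\emph{Moving a pair.} Take two nodes that contribute to $Q_s$. While both are movable, let $\alpha\leq\beta$ be their starting positions and proceed as follows. If $\beta-p(\beta)\geq\alpha$, move only the node at $\beta$. Otherwise move both nodes. Positions decrease, so the process ends.

A move of the first kind does not increase the distance between the starting positions. A move of the second kind increases it by at most $|p(\alpha)-p(\beta)|$, which is at most the variation of $p$ on $[\alpha,\beta]$. After such a move both nodes start before $\alpha$. The intervals $[\alpha,\beta]$ belonging to moves of the second kind are thus disjoint, and the total increase is at most $2c$.

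We end with two nodes of the original types that start at most $3w+2c\leq4w$ apart. Both lie within $O(K)$ of $[x,x']$, and one of them is not movable. Call that one $A$ and the other $B$. Ignoring their order loses only a factor of two.

\emph{Counting.} By~\eqref{eq:density}, a fixed $A$ leaves $O(hw/s)$ choices for $B$. If $A$ is not contained in the core, it meets one of two intervals of length $O(K)$. This case gives $O(hK/s)\cdot O(hw/s)$ pairs.

Otherwise the owner $Z$ of $A$ contains an uncopied position of the core, or meets a segment without being good for it. By Lemma~\ref{lem:consistent} there are $O(c\log^2n)$ such blocks $Z$. If $Z$ was formed in step 2, it gives $O(\log n)$ choices for $A$.

Suppose that $Z$ was formed in step 1. Since it owns a node of $F_s$, it is longer than $s$ and its children, which all have the same length, have length at most $s$. So $Z$ owns every node of $F_s$ that meets it, and these nodes have $O(\log n)$ types. The node $B$ is either one of them, or starts within $4w$ of an end of $Z$.

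For either kind of $Z$ we get $O(\log n\cdot hw/s)$ pairs of types. Altogether
\[
|Q_s|=O\big(h^2Kw/s^2+c\log^3n\cdot hw/s\big)=O(\log^5n\cdot Kc/s),
\]
where we used $w=4c$ and $c\leq K$.
\qed
\end{proof}

\subsection{Building the oracle}

The construction does not need to know the two paths. It lists the sets $Q_s$ and gives up if one of them is too large.

\begin{lemma}\label{lem:try}
There is a fast procedure $\Try(x,x')$ with $\Ot(x'-x+Kc)$ work that either fails or returns a $4c$-oracle for $[x-5K,x'+5K)$. It does not fail if the strip is repetitive.
\end{lemma}
\begin{proof}
We list $Q_w$ directly with $\Ot(|J|)$ work, keeping one representative pair of nodes for each element. By~\eqref{eq:density}, a node of $F_s$ consists of $O(h)$ nodes of $F_{s/2}$, and its type determines theirs. So we obtain $Q_{s/2}$ by splitting the representatives of $Q_s$ and removing duplicates. We fail as soon as some $|Q_s|$ exceeds $\lambda Kc/s$. By Lemma~\ref{lem:count} this does not happen for a repetitive strip.

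For $s=1,2,4,\dots,w$ and each element of $Q_s$, we now compute the network of the mismatching cells in its rectangle, translated to the origin. It has width $O(s)$. For $s>1$ it is a product of $O(h^2)$ translated networks from the previous scale, by part 1 of Lemma~\ref{lem:network}. Each scale takes $\Ot(s|Q_s|)=\Ot(Kc)$ work.

Let $A\in F_w$ meet $J$, and let $A'\in F_s$ lie within $A$. The \emph{bar} of $A'$ is the network of the mismatching cells in $A'\times C(A)$. It is the product, from left to right, of $O(hw/s)$ stored networks. Any $t$ consecutive factors have total width $O(ts)$, so a balanced product gives the bar with $\Ot(w)$ work. We compute the bars of all $O(h|J|/w)$ nodes of $F_w$ that meet $J$, and store a balanced tree of their products. All indices in this tree lie in $[-3w,3w]$, so the work is $\Ot(|J|)$.

To answer a query, we partition its interval as follows. The nodes of $F_w$ that it contains are covered by $O(\log n)$ stored products. For each $s<w$ we take the nodes of $F_s$ that it contains and whose enclosing node in $F_{2s}$ it does not contain. These lie within two nodes of $F_{2s}$, so there are $O(h)$ of them, and we compute their bars. The product of all these networks in row order is a valid answer and takes $\Ot(w)$ work.
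\qed
\end{proof}

\section{Edit distance in parallel}\label{sec:edit}

Fix a power of two $K=O(n)$. We show how to decide whether $\id(X,Y)\leq K$ and, if so, to find a cheapest path. We may assume that $X$ is nonempty and that the lengths of $X$ and $Y$ differ by at most $K$. Define sets of diagonals
\[
D_0=\{0\},\qquad D_{|X|}=\{|Y|-|X|\},\qquad D_i=[-K,K]\quad\text{for }0<i<|X|.
\]
For an interval $I=[a,b)$, an \emph{$I$-path} starts in row $a$ on a diagonal of $D_a$ and ends in row $b$ on a diagonal of $D_b$. Let $f(I)$ be the least cost of an $I$-path. By Lemma~\ref{lem:grid}, $f([0,|X|))=\id(X,Y)$. A path of cost at most $K$ from $(0,0)$ stays within the diagonals $[-K,K]$. Cutting it into pieces shows that
\begin{equation}\label{eq:sum}
\text{if $\id(X,Y)\leq K$, then }\sum_I f(I)\leq K\text{ for any family of disjoint intervals.}
\end{equation}

We compute cheapest paths from the bottom up in the tree that halves $[0,|X|)$ recursively. By~\eqref{eq:sum} we can afford about $Kc$ work at a node of cost $c$. At such a node we build an oracle as far as possible on each side of the midpoint. Where the construction fails, a cheapest path for the node must have met the path already known for that half, and can follow it from there.

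\begin{lemma}\label{lem:merge}
Let $I=[a,b)$ and let $c\leq K$ be a power of two. If $b-a>1$, suppose that we are given cheapest paths $\rho_1$ and $\rho_2$ for the halves $[a,r)$ and $[r,b)$, each of cost at most $c$. A fast procedure with $\Ot(b-a+Kc)$ work decides whether $f(I)\leq c$ and, if so, finds a cheapest $I$-path.
\end{lemma}
\begin{proof}
Suppose first that $b-a>1$. If $\Try(a,r)$ succeeds, put $a'=a$ and $D=D_a$. Otherwise use binary search to find $a'\in[a,r)$ such that $\Try(a',r)$ fails and $\Try(a'+1,r)$ succeeds. As $\Try(r,r)$ succeeds, this search needs no monotonicity. In this second case let $u$ be the first vertex of $\rho_1$ in row $a'$, and let $D$ consist of its diagonal.

We treat the other half symmetrically. If $\Try(r,b)$ succeeds, put $b'=b$ and $D'=D_b$. Otherwise find $b'\in(r,b]$ such that $\Try(r,b')$ fails and $\Try(r,b'-1)$ succeeds. Then let $u'$ be the last vertex of $\rho_2$ in row $b'$, and let $D'$ consist of its diagonal. In all cases the two successful calls give a $4c$-oracle for $[a'-4K,b'+4K)$.

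We have $D\subseteq[-2K,2K]$. Divide $D$ into $O(K/c)$ groups, each within $c$ of a centre $g\in[-2K,2K]$. Apply Lemma~\ref{lem:band} to all groups in parallel, between rows $a'$ and $b'$ and with the same oracle. With $\Ot(Kc)$ work this gives a cheapest path from $D$ in row $a'$ to $D'$ in row $b'$, provided that its cost is at most $c$. If $u$ is defined, we prepend the part of $\rho_1$ up to $u$. If $u'$ is defined, we append the part of $\rho_2$ from $u'$. The result is an $I$-path. We return it if it exists and costs at most $c$, and otherwise report that $f(I)>c$.

For correctness, assume that $f(I)\leq c$. It suffices to show that some cheapest $I$-path has the prefix and the suffix that we attached. Take any cheapest $I$-path $\rho$ and cut it at its first vertex in row $r$. All of $\rho$, $\rho_1$ and $\rho_2$ stay within the diagonals $[-2K,2K]$.

If $u$ is defined, then $\Try(a',r)$ failed, so the strip from $a'$ to $r$ is not repetitive. The first part of $\rho$ therefore shares a vertex $q$ with the part of $\rho_1$ from $u$ onwards. The prefix of $\rho_1$ up to $q$ costs no more than that of $\rho$, since otherwise exchanging them would give a cheaper $[a,r)$-path than $\rho_1$. We may thus replace the prefix of $\rho$ by that of $\rho_1$. This leaves the second part of $\rho$ untouched. If $u'$ is defined, the symmetric argument replaces a suffix of that second part by a suffix of $\rho_2$ through $u'$.

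Finally, if $b-a=1$ then $\Try(a,b)$ succeeds, and we apply Lemma~\ref{lem:band} as above with $a'=a$, $b'=b$, $D=D_a$ and $D'=D_b$.
\qed
\end{proof}

\begin{lemma}\label{lem:threshold}
A fast procedure with $\Ot(n+K^2)$ work decides whether $\id(X,Y)\leq K$ and, if so, finds a cheapest path from $(0,0)$ to $(|X|,|Y|)$.
\end{lemma}
\begin{proof}
We first descend the tree level by level. For $I=[a,b)$ we have $f(I)=0$ exactly when $X[a\dd b)=Y[a+d\dd b+d)$ for some $d\in D_a\cap D_b$, which takes $O(K)$ work to test. In that case we record the path and do not visit the children. If more than $K$ intervals on a level have $f(I)>0$, we reject, as~\eqref{eq:sum} allows. The descent takes $\Ot(K^2)$ work.

We then ascend level by level. On each level we run rounds $c=1,2,4,\dots,K$. In round $c$ we apply Lemma~\ref{lem:merge}, in parallel, to each visited and unsolved interval whose halves, if any, have cost at most $c$. An interval that is still unsolved after round $c$ either has cost more than $c$ or has a half of cost more than $c$. If $\id(X,Y)\leq K$, then~\eqref{eq:sum} shows that there are at most $2K/c$ such intervals, and none when $c=K$. We reject if either bound is violated.

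On every input, round $c$ therefore handles $O(K/c)$ disjoint intervals. Its work is $\Ot(n+(K/c)\cdot Kc)=\Ot(n+K^2)$. There are $O(\log^2n)$ rounds in total and each is fast. If we never reject, the root is solved with cost at most $K$.
\qed
\end{proof}

We apply Lemma~\ref{lem:threshold} to the two strings with $\$$ symbols inserted, for $K=1,2,4,\dots$ until it accepts. The last value is $O(k+1)$. Lemmas~\ref{lem:grid} and~\ref{lem:dollar} convert the path into edits, which proves our main result.

\begin{theorem}\label{thm:main}
The edit distance $k$ of two strings of length at most $n$, together with an optimal sequence of edits, can be computed deterministically with $\Ot(n+k^2)$ work and polylogarithmic depth.
\end{theorem}

\section{Circuits and optimality}\label{sec:circuits}

An algorithm with $\Ot(n+k^{2-\varepsilon})$ work, for a constant $\varepsilon>0$, would compute edit distance sequentially in strongly subquadratic time. Backurs and Indyk~\cite{BI} showed that this would refute the Strong Exponential Time Hypothesis. Under that hypothesis the exponent in Theorem~\ref{thm:main} cannot be improved at any depth.

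Low depth also lets us dispense with random access. The usual simulation of a PRAM by a circuit pays for the whole memory in each round. Applied to an algorithm with $k$ rounds it gives size $\Omega(nk)$, but here it loses only polylogarithmic factors.

\begin{theorem}
For all $k\leq n$ there is a Boolean circuit of size $\Ot(n+k^2)$ and polylogarithmic depth that computes $\min(\ed(X,Y),k+1)$ for strings of length at most $n$ with $O(\log n)$-bit symbols.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:dollar} and~\ref{lem:threshold}, this value is computed on every input by $W=\Ot(n+k^2)$ processors in $t=\log^{O(1)}n$ steps. Keep a list of the input words and of all writes so far, which has $O(Wt)$ entries. In each step, sort the read requests together with this list by address and time, using a sorting network~\cite{Batcher}. A prefix computation passes the latest written value to each request, and a second sort returns the answers to the processors. Word operations have circuits of polylogarithmic size. Each step thus takes size $\Ot(Wt)$ and polylogarithmic depth.
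\qed
\end{proof}

\section{Open problems}\label{sec:open}

We have not tried to limit the number of logarithmic factors, and it is large. It remains open whether polylogarithmic depth is possible with exactly $O(n+k^2)$ work.

For $k$-difference matching, Theorem~\ref{thm:kdiff} is within polylogarithmic factors of the sequential bound of Landau and Vishkin. When $k$ is well below $\sqrt m$, the sequential bound $\Ot(n+k^3n/m)$ of~\cite{Koc26} is smaller. We do not know whether it can be attained in polylogarithmic depth.

Finally, the exchange argument of Lemma~\ref{lem:merge} does not depend on unit costs, but the representation of a band by a permutation does. It would be interesting to know whether the bounds for weighted edit distance in~\cite{CKW23,GK} can be matched by fast parallel algorithms.

\end{document}
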